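\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\f}{\mathbf f}
\newcommand{\g}{\mathbf g}
\newcommand{\p}{\mathbf p}
\newcommand{\n}{\mathbf n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}

\title{A multilevel method with optimal convergence rate for\\ block-Toeplitz systems with arbitrary zeros of the symbol}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known convergence proofs for multigrid methods and matrix algebra preconditioners for ill-conditioned multilevel Toeplitz systems need hypotheses on the zeros of the symbol. We construct a multilevel preconditioner that needs none. It is a sum of windowed block-circulant matrices, its subspaces do not depend on the coefficients of the symbol, and it is applied in $O(N\log N)$ operations to a system of order $N$. We prove that the preconditioned matrix has a condition number bounded independently of $N$. The result holds for every nonnegative scalar trigonometric polynomial in any number of variables, for every nonnegative matrix-valued trigonometric polynomial in one or two variables, and, in any dimension, for all matrix-valued sums of squares with nonnegative polynomial weights. The last class contains the finite element symbols. The bound depends only on the number of levels, the block size and the degree of the representation. It is therefore uniform in all coefficients, and the symbol may be singular on curves or surfaces. The main step is a uniform extension theorem for matrix-weighted polynomials, which replaces the Muckenhoupt condition that block symbols do not satisfy in general.
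\end{abstract}

\section{Introduction}

Discretizing a constant coefficient differential problem on a Cartesian grid leads to a banded multilevel Toeplitz matrix $T_\n(\f)$. Its entries are $d\times d$ blocks when the problem is a system or the elements have high order. If the symbol $\f\ge0$ is singular somewhere, the matrix is ill-conditioned, and one looks for an iteration that is cheap and converges at a rate independent of the size. With two or more levels, preconditioners taken from the circulant and related algebras are in general neither superlinear \cite{ST} nor spectrally equivalent \cite{NSV}.

Symbol-based multigrid methods \cite{FS,ADS,AD} overcome this difficulty for suitable isolated zeros. Bolten, Donatelli, Ferrari and Furci \cite{BDFF}, whose paper is our starting point, treat matrix-valued symbols for which a single eigenvalue vanishes at a single point. They give conditions on the projector for two-grid and V-cycle optimality, with proofs in the block-circulant case. Their later analysis of aggregation \cite{BDFF2} keeps this hypothesis. Multigrid methods for several zeros and for certain anisotropies are studied in \cite{HS,FH}, and $\tau$ preconditioners for symbols comparable to a sum of univariate ones in \cite{Hon}. Outside the Toeplitz literature, diagonally dominant systems can be solved in nearly linear time \cite{SpT}, while nested dissection \cite{George} applies to any stencil at cost $O(N^{3/2})$ with two levels and $O(N^2)$ with three. To our knowledge, no solver of nearly linear cost was known for a general nonnegative trigonometric polynomial, even a scalar one in two variables.

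We remove the hypotheses on the zeros, and we work with the Toeplitz matrix itself. Theorem \ref{th:main} gives an explicit preconditioner $B$, applicable in $O(N\log N)$ operations, such that
\[
C^{-1}\,T_\n(\f)^{-1}\le B\le C\,T_\n(\f)^{-1}
\]
for every symbol $\f=\sum_\nu\sigma_\nu\p_\nu^H\p_\nu$ with nonnegative scalar trigonometric polynomials $\sigma_\nu$ and polynomial rows $\p_\nu$. The constant depends only on the number of levels, the block size and the degrees. This class contains all nonnegative scalar trigonometric polynomials, all nonnegative matrix-valued ones with at most two levels, the finite element symbols and, up to spectral equivalence, all the symbols of \cite{BDFF}. It also contains symbols for which no Galerkin hierarchy with standard coarsening and bounded stencils and block sizes has the approximation property (Proposition \ref{prop:curve}).

The method is an additive subspace correction \cite{Xu,Oswald}. The grid is covered by boxes that shrink geometrically towards each face, and each box carries windowed plane waves multiplied by vector polynomials of bounded degree. Oscillatory coarse spaces go back to \cite{Hack,BL}, and the decomposition is a relative of the $\varphi$-transform \cite{FJ}. For $d=1$ its stability in one variable is a discrete form of the Littlewood--Paley theory of Hardy spaces with $A_\infty$ weights \cite{StT}, and the new point is that it yields a multilevel Toeplitz preconditioner. The corresponding theory for matrix weights \cite{Volberg,FR,BHYY} assumes a matrix Muckenhoupt condition, which block symbols do not satisfy uniformly. We replace it by an extension property. We show that this property implies stability with constants independent of the block size, and then we prove it uniformly for the whole class of symbols.

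Section \ref{sec:sub} recalls subspace correction methods. Section \ref{sec:method} defines the symbols and the projectors and states the main theorem. Section \ref{sec:one} treats one level with blocks of arbitrary size, and Section \ref{sec:multi} completes the proof for any number of levels. Applications are given in Section \ref{sec:appl}, and the limits of the result are discussed in Section \ref{sec:concl}.

\section{Subspace correction methods}\label{sec:sub}

Let $A\in\C^{N\times N}$ be positive definite and put $\|u\|_A^2=u^HAu$. For Hermitian matrices, $X\le Y$ means that $Y-X$ is positive semidefinite. Given a finite family of subspaces $V\subseteq\C^N$, let the columns of the projector $P_V$ be a basis of $V$, and set
\begin{equation}\label{eq:B}
B=\sum_V P_V\,(P_V^HAP_V)^{-1}P_V^H .
\end{equation}

\begin{theorem}[\cite{Xu,Oswald}]\label{th:schwarz}
Assume that
\begin{itemize}
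\item[(a)] every $u\in\C^N$ is a sum $\sum_Vu_V$ with $u_V\in V$ and $\sum_V\|u_V\|_A^2\le\gamma_1\|u\|_A^2$;
\item[(b)] $\|\sum_Vu_V\|_A^2\le\gamma_2\sum_V\|u_V\|_A^2$ for all $u_V\in V$.
\end{itemize}
Then $\gamma_1^{-1}A^{-1}\le B\le\gamma_2A^{-1}$.
\end{theorem}

We call such a family a \emph{stable splitting} with constants $(\gamma_1,\gamma_2)$. If each subspace is split again, the constants multiply. If $c_1A\le\tilde A\le c_2A$, the same splitting is stable for $\tilde A$, with both constants multiplied by $c_2/c_1$.

\section{A multilevel method for block-Toeplitz matrices}\label{sec:method}

\subsection{Block-Toeplitz matrices and admissible symbols}

Let $\T$ be the unit circle. Integrals over circles and tori are taken with respect to the rotation invariant probability measure, and $\|\cdot\|_2$ is the norm of $L^2(\T)$ or $L^2(\T^m)$. We write $\Pi_n$ for the scalar polynomials of degree less than $n$. The \emph{support} of a polynomial is the set of exponents of its nonzero coefficients.

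Let $\f(z)=\sum_j\hat\f_jz^j$ be a $d\times d$ matrix-valued trigonometric polynomial on $\T^m$, with $\f\ge0$. For $\n=(n_1,\dots,n_m)$, the matrix $T_\n(\f)=(\hat\f_{i-j})_{0\le i,j<\n}$ has order $N=dn_1\cdots n_m$. We identify $\C^N$ with $\Pi_{n_1}\otimes\dots\otimes\Pi_{n_m}\otimes\C^d$, so that
\[
u^HT_\n(\f)u=\int_{\T^m}u(z)^H\f(z)u(z)=:\|u\|_\f^2 .
\]

\begin{definition}
Let $r\ge1$. The class $\cC_r$ of \emph{admissible symbols} consists of the finite sums
\begin{equation}\label{eq:class}
\f(z)=\sum_\nu\sigma_\nu(z)\,\p_\nu(z)^H\p_\nu(z),\qquad z\in\T^m,
\end{equation}
where the $\sigma_\nu\ge0$ are scalar trigonometric polynomials and the $\p_\nu$ are $1\times d$ rows of polynomials, all of degree at most $r$ in each variable. We put $R=2r$, which bounds the degree of $\f$ in each variable.
\end{definition}

We use the matrix Fej\'er--Riesz theorem \cite{DR} in the following form. A matrix-valued trigonometric polynomial $W\ge0$ in one variable equals $G^HG$ on $\T$, where $G$ is a square matrix polynomial with $\deg G\le\deg W$. If $W>0$ on $\T$, then $G$ can be taken invertible on the closed unit disc. If $W\not\equiv0$ is scalar, then $G$ can be taken without zeros in the open disc.

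\begin{lemma}\label{lem:class}
Let $\f\ge0$ be a $d\times d$ trigonometric polynomial of degree at most $r$ in each variable.
\begin{enumerate}
\item If $d=1$ or $m=1$, then $\f\in\cC_r$.
\item If $m=2$, then $\f\in\cC_{r'}$ for some $r'$.
\item If $\dim\ker\f(z)\le1$ for all $z\in\T^m$, then $c_1\g\le\f\le c_2\g$ for an admissible $\g$ and constants $c_1,c_2>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $d=1$ take $\sigma=\f$ and $\p=1$. For $m=1$ use the Fej\'er--Riesz theorem. Item 2 is the theorem that a positive semidefinite matrix-valued trigonometric polynomial in two variables is a finite sum of Hermitian squares of matrix polynomials \cite{Dri,DKMV}.

For item 3 let $d\ge2$ and $\g=\f^2+(\det\f)I_d$. This symbol is admissible, because $\f^2$ is the Hermitian square of the polynomial $(z_1\cdots z_m)^r\f$. By compactness, all eigenvalues of $\f$ except the smallest are bounded away from zero. Hence $\det\f$ is comparable to the smallest eigenvalue, and $\g$ is comparable to $\f$.
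\end{proof}

\subsection{Projectors for block-Toeplitz matrices}\label{sec:proj}

Fix an integer $k\ge0$ and put $D=k+R$. Let $L_0$ be the least power of two with $L_0\ge8(D+1)$, and let $L_i=4^iL_0$. Fix once and for all a smooth nondecreasing function $\chi$ that is $0$ on $(-\infty,-3/4]$ and $1$ on $[-1/2,\infty)$. The window of scale $L$ of an interval of integers $J=[x_0,x_1)$ is
\[
\psi_x=\chi\Big(\frac{x-x_0}{L}\Big)\chi\Big(\frac{x_1-x}{L}\Big),\qquad
\Psi^{J,L}(z)=\sum_{x\in\mathbb Z}\psi_xz^x .
\]
It equals $1$ on $[x_0-L/2,x_1+L/2]$ and vanishes outside $(x_0-3L/4,x_1+3L/4)$.

We define a family $\cV_n$ of subspaces of $\Pi_n$. If $n<8L_0$, its only member is $\Pi_n$. Otherwise let $\ell\ge0$ be the largest integer with $2L_{\ell+1}\le n$, and consider the intervals
\begin{equation}\label{eq:intervals}
\begin{aligned}
&[L_{i-1},L_{i+1})\ \text{ and }\ [n-L_{i+1},n-L_{i-1}),&&\text{of scale }L=L_{i-1},\quad 1\le i\le\ell,\\
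&[L_\ell,n-L_\ell),&&\text{of scale }L=L_\ell .
\end{aligned}
\end{equation}
Each has length at most $32L$ and is contained in $[L,n-L)$. The family $\cV_n$ consists of the two \emph{end spaces} $\Pi_{L_1}$ and $z^{n-L_1}\Pi_{L_1}$, and of the spaces
\[
V_{J,\omega}=\Psi^{J,L}(z/\omega)\,\Pi_{k+1},\qquad \omega^M=1,\quad M=64L,
\]
where $J$ runs through \eqref{eq:intervals}. They lie in $\Pi_n$ because $k\le L/8$. The scales are geometric, so $\cV_n$ has $O(n)$ members, each of dimension at most $8L_0$.

The preconditioner $B_\n(\f)$ is the matrix \eqref{eq:B} for $A=T_\n(\f)$ and the subspaces
\begin{equation}\label{eq:spaces}
V_1\otimes\dots\otimes V_m\otimes\C^d,\qquad V_i\in\cV_{n_i}.
\end{equation}

\subsection{Optimality and computational cost}

\begin{theorem}\label{th:main}
For all $m,d,r$ there is an integer $k_0$, equal to $0$ if $d=1$, with the following property. For every $k\ge k_0$ there is $C=C(m,d,r,k)$ such that
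\begin{equation}\label{eq:main}
C^{-1}\,T_\n(\f)^{-1}\le B_\n(\f)\le C\,T_\n(\f)^{-1}
\end{equation}
for all $\f\in\cC_r$ and all $\n$ for which $T_\n(\f)$ is nonsingular. The preconditioner is built in $O(N)$ operations and storage, and it is applied in $O(N\log N)$ operations. Hence the preconditioned conjugate gradient method reduces the energy norm of the error by a factor $\varepsilon\le1/2$ in $O(N\log N\,\log(1/\varepsilon))$ arithmetic operations. All implied constants depend only on $m,d,r,k$.
\end{theorem}

We verify the cost here. The estimate \eqref{eq:main} is proved in Sections \ref{sec:one} and \ref{sec:multi}.

In $V_{J,\omega}$ use the basis $z^j\Psi^{J,L}(z/\omega)$, $0\le j\le k$. The inner products of $u$ with these vectors are $\sum_x\psi_x\omega^xu_{x+j}$. For each $j$ they are obtained for all $\omega$ from one FFT of length $M$. With $m$ levels, each choice of an interval or an end space in every direction requires a bounded number of multidimensional FFTs, and the sizes of all these transforms add up to $O(N)$. The prolongations are the adjoint operations. Thus $B_\n(\f)$ is a sum of windowed multilevel block-circulant matrices, a form to which the negative results of \cite{ST,NSV} do not apply.

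There are $O(N)$ Galerkin matrices, each of bounded order. With one level, the block $(j,j')$ of the matrix belonging to $V_{J,\omega}$ is
\[
\sum_{|y|\le R}\hat\f_y\,\omega^{y-j+j'}c_{y-j+j'},\qquad c_t=\sum_x\psi_{x+t}\psi_x .
\]
With $m$ levels the scalar factors of the different directions multiply. Only the $c_t$ with $|t|\le D$ are needed, so all Galerkin matrices are formed and factored in $O(N)$ operations.

\section{Convergence for unilevel block-Toeplitz matrices}\label{sec:one}

In this section $E$ is a finite-dimensional Hilbert space, and $W$ is a trigonometric polynomial of degree at most $R$ whose values on $\T$ are positive definite operators on $E$. The constants $C,c>0$, and those implicit in $\asymp$, depend only on $k$ and $R$. In particular they are \emph{independent of $\dim E$}. Later $E$ will contain all the other levels.

Write $W=G^HG$ with $\deg G\le R$ and $G$ invertible on the closed disc. For an $E$-valued $h$ that is analytic near the closed disc, the energy norm is $\|h\|=\|Gh\|_2$. We denote by $h_{<L}$ the sum of the terms of $h$ of degree less than $L$. For an $E$-valued polynomial $g$ and $|a|<1$, put
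\[
|g|_a^2=\sum_{j\ge0}(1-|a|)^{2j}\,\big|g^{(j)}(a)/j!\big|^2 .
\]

\begin{definition}\label{def:ext}
The symbol $W$ has the \emph{extension property} with constant $\Lambda\ge1$ if, for every $|a|<1$ and $y\in E$, there is an $E$-valued polynomial $q$ with
\[
\deg q\le k,\qquad q(a)=y,\qquad |Gq|_a\le\Lambda\,|G(a)y| .
\]
\end{definition}

\begin{remark}
For $k=0$ this is a condition of $A_\infty$ type, and it is not uniform for block symbols. Take $W=\p^H\p+\varepsilon I_2$ with $\p=(z,-1)$, and $y=(1,0)^T$. Then $|Gy|_0\ge1$, whereas $|G(0)y|\le\|(1,z)^T\|=\sqrt{2\varepsilon}$.
\end{remark}

\begin{theorem}\label{th:one}
The spaces $V\otimes E$, $V\in\cV_n$, satisfy condition {\rm(b)} of Theorem \ref{th:schwarz} for $T_n(W)$ with $\gamma_2=C$. If $W(z)$ and $W(1/z)$ have the extension property with constant $\Lambda$, they also satisfy condition {\rm(a)} with $\gamma_1=C\Lambda^{14}$.
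\end{theorem}

We begin with some elementary estimates. Let $L\ge L_0$ be an integer and $\rho=1-1/L$. By Taylor's formula, if $\deg g\le D$ and $\xi,\eta\in\T$, then
\begin{equation}\label{eq:growth}
|g(\eta)|+|g|_{\rho\eta}\le C(1+L|\eta-\xi|)^D\,|g|_{\rho\xi}.
\end{equation}
Let $J=[L,x_1)$ have length at most $32L$, and let $\Psi=\sum\psi_xz^x$ be either $\Psi^{J,L}$ or $\Psi^{J,L/2}$. The sequences $\psi_x$ and $\psi_x\rho^{-x}$ vanish outside $[0,34L]$, and their differences of order $j$ are $O(L^{-j})$. Summation by parts gives
\begin{equation}\label{eq:decay}
|\Psi(\eta)|+|\Psi(\eta/\rho)|\le CL(1+L|\eta-1|)^{-D-2},\qquad\eta\in\T .
\end{equation}
Together, \eqref{eq:growth} and \eqref{eq:decay} produce the kernel $\Theta(\eta)=L(1+L|\eta-1|)^{-2}$, which satisfies
\begin{equation}\label{eq:kernel}
\int_\T\Theta\le C,\qquad \frac1M\sum_{\omega^M=1}\Theta(\omega\eta)\le C\qquad(M=64L,\ \eta\in\T).
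\end{equation}

Suppose that $W$ has the extension property and that $h$ is analytic near the closed disc. For $|\zeta|=\rho$, let $q_\zeta$ minimize $|Gq|_\zeta$ among the polynomials of degree at most $k$ with $q(\zeta)=h(\zeta)$. The minimizer depends continuously on $\zeta$, and
\begin{equation}\label{eq:local}
q_\zeta(w)=h(\zeta)+(w-\zeta)Y_\zeta(w),\qquad \deg Y_\zeta<k,\qquad |Gq_\zeta|_\zeta\le\Lambda\,|(Gh)(\zeta)| .
\end{equation}
For $k=0$ we have $Y_\zeta=0$.

\subsection{Splitting by the distance from the boundary}

Multiplying the coefficients of $h$ by a smooth cutoff can increase the energy without bound when the symbol is matrix-valued. The next lemma provides a substitute.

\begin{lemma}\label{lem:trunc}
Let $W$ have the extension property with constant $\Lambda$. For every integer $L\ge L_0$ and every polynomial $h$, there is a polynomial $S_Lh$ such that
\[
S_Lh\equiv h \pmod{z^L},\qquad \deg S_Lh<4L-R,\qquad \|S_Lh\|\le C\Lambda\,\|(Gh)_{<L}\|_2 .
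\]
\end{lemma}

\begin{proof}
Let $F=(Gh)_{<L}$. The function $G^{-1}F$ is analytic near the closed disc and congruent to $h$ modulo $z^L$. We replace $h$ by it, so that $Gh=F$. With $\Psi=\Psi^{[L,2L),L}$, define
\[
v(w)=\int_{|\zeta|=\rho}\Psi(w/\zeta)\,q_\zeta(w).
\]
This polynomial has degree at most $11L/4+k<4L-R$. By \eqref{eq:growth}, \eqref{eq:decay} and \eqref{eq:local},
\[
|(Gv)(\eta)|\le C\Lambda\int_{\xi\in\T}\Theta(\eta/\xi)\,|F(\rho\xi)|,\qquad\eta\in\T .
\]
Young's inequality gives $\|v\|\le C\Lambda\|F\|_2$.

Inserting \eqref{eq:local} into the definition of $v$, we find
\[
v(w)=\sum_x\psi_xh_xw^x+\sum_x(\psi_{x-1}-\psi_x)\,w^x\int_{|\zeta|=\rho}\zeta^{1-x}Y_\zeta(w).
\]
Since $\psi=1$ on $[L/2,5L/2]$, the second sum has no exponents in $[L/2+k,5L/2]$. Hence $v_x=h_x$ for $L-R\le x<L$.

Put $S_Lh=h_{<L}+v-v_{<L}$. Its coefficients are those of $h$ for $x<L$ and those of $v$ for $x\ge L-R$. As $\deg G\le R$, the coefficients of $G\,S_Lh$ are those of $F$ for $x<L$ and those of $Gv$ for $x\ge L$. Therefore $\|S_Lh\|^2\le\|F\|_2^2+\|v\|^2$.
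\end{proof}

Telescoping these truncations would lose a factor equal to the number of scales. We avoid the loss by a version of Widman's hole-filling argument \cite{Widman}.

\begin{lemma}\label{lem:dyadic}
Let $W$ have the extension property with constant $\Lambda$. Every polynomial $h$ is a finite sum $\sum_{i\ge0}h^{(i)}$, where $h^{(0)}$ is supported in $[0,L_1)$, $h^{(i)}$ is supported in $[L_{i-1},L_{i+1})$ for $i\ge1$, and
\[
\sum_i\|h^{(i)}\|^2\le C\Lambda^6\|h\|^2 .
\]
\end{lemma}

\begin{proof}
Write $h=\sum_{j\ge0}u_j$, where $u_j\in\Pi_{L_j}\otimes E$ and, for $j\ge1$, $u_j$ is orthogonal to $\Pi_{L_{j-1}}\otimes E$ in the energy inner product. The sum is finite and $\sum_j\|u_j\|^2=\|h\|^2$. Define
\[
t_{-1,j}=0,\qquad t_{ij}=S_{L_i}u_j\quad(0\le i<j),\qquad t_{ij}=u_j\quad(i\ge j).
\]
Fix $j$ and let $e_i=\|(Gu_j)_{<L_i}\|_2$. For $0\le i\le j-2$, the polynomial $t_{ij}$ has degree less than $L_{j-1}$, so $Gt_{ij}$ is orthogonal to $Gu_j$ in $L^2$. These two polynomials agree below the exponent $L_i$, and $\deg Gt_{ij}<L_{i+1}$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:trunc},
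\[
e_i^2\le(e_{i+1}^2-e_i^2)^{1/2}\,\|t_{ij}\|\le C\Lambda\,(e_{i+1}^2-e_i^2)^{1/2}\,e_i ,
\]
where we may take $C\ge1$. Thus $e_i\le\vartheta e_{i+1}$, with $\vartheta=(1+C^{-2}\Lambda^{-2})^{-1/2}\ge1/2$. Since $e_{j-1}\le\|u_j\|$, it follows that
\[
\|t_{ij}\|\le C\Lambda\,\vartheta^{j-i}\|u_j\|,\qquad 0\le i\le j .
\]

Now put $h^{(i)}=\sum_{j\ge i}(t_{ij}-t_{i-1,j})$. These polynomials add up to $h$. They have the stated supports, because $t_{ij}\equiv u_j$ modulo $z^{L_i}$ and $\deg t_{ij}<L_{i+1}$. Young's inequality for sequences gives $\sum_i\|h^{(i)}\|^2\le C\Lambda^2(1-\vartheta)^{-2}\|h\|^2$, and $1-\vartheta\ge c\Lambda^{-2}$.
\end{proof}

\subsection{Splitting by frequency}

\begin{lemma}\label{lem:freq}
Let $J$ be one of the intervals \eqref{eq:intervals}, of scale $L$. Let $\Psi=\Psi^{J,L}$, and let $\omega$ run through the $M$-th roots of unity, $M=64L$.
\begin{enumerate}
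\item If $v_\omega=\Psi(\cdot/\omega)\,y_\omega$ with $y_\omega\in\Pi_{k+1}\otimes E$, then
\[
\|v_\omega\|^2\asymp L\,|Gy_\omega|_{\rho\omega}^2,\qquad \Big\|\sum_\omega v_\omega\Big\|^2\le C\sum_\omega\|v_\omega\|^2 .
\]
\item If $W$ has the extension property with constant $\Lambda$, then every $h$ supported in $J$ is a sum $\sum_\omega v_\omega$ of this form with $\sum_\omega\|v_\omega\|^2\le C\Lambda^2\|h\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by a power of $z$ preserves the energy, so we may translate $J$ and assume $J=[L,x_1)$.

1. By \eqref{eq:growth} and \eqref{eq:decay}, $|(Gv_\omega)(\eta)|\le C\Theta(\eta/\omega)|Gy_\omega|_{\rho\omega}$ on $\T$. The Cauchy--Schwarz inequality and \eqref{eq:kernel} give
\[
\Big\|\sum_\omega v_\omega\Big\|^2\le CL\sum_\omega|Gy_\omega|_{\rho\omega}^2 ,
\]
which includes the upper bound for a single $v_\omega$.

For the lower bound, let $I$ be the arc $|\arg(\eta/\omega)|\le1/(34L)$. The window is nonnegative, has sum at least $L$, and is supported in an interval of length less than $34L$. Hence $|\Psi(\eta/\omega)|\ge L/2$ on $I$. Moreover $\int_I|g|^2\ge cL^{-1}|g|_{\rho\omega}^2$ whenever $\deg g\le D$. Indeed, in the variable $t=L(\eta/\omega-\rho)$ the number $|g|_{\rho\omega}$ is the norm of the coefficient vector of $g$, and $I$ becomes an arc of length $1/17$ and radius $L$ inside $|t|\le2$. It suffices to apply Lagrange interpolation at $D+1$ equally spaced points of one half of this arc, and to average over their shifts. Thus $\|v_\omega\|^2\ge cL|Gy_\omega|_{\rho\omega}^2$.

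2. Let $F=Gh$ and $\Phi=\Psi^{J,L/2}$. With $Y_\zeta$ from \eqref{eq:local}, define the polynomial in two variables
\[
H(z,w)=h(z)+(w-z)\int_{|\zeta|=\rho}\Phi(z/\zeta)\,Y_\zeta(w).
\]
It has degree at most $k$ in $w$, and $H(w,w)=h(w)$. Its exponents in $z$ lie in $[L/2,x_1+L/2]$, where $\psi=1$. For such an exponent $x$ we have $M^{-1}\sum_\omega\Psi(w/\omega)\omega^x=w^x$, since the support of $\psi$ is shorter than $M$. Therefore
\begin{equation}\label{eq:sampling}
h(w)=\sum_\omega v_\omega(w),\qquad v_\omega(w)=M^{-1}\Psi(w/\omega)H(\omega,w).
\end{equation}

To estimate $H$, put $\Delta_\zeta(w)=\big(G(w)q_\zeta(w)-F(\zeta)\big)/(w-\zeta)$. This is a polynomial in $w$, and $|\Delta_\zeta|_\zeta\le L|Gq_\zeta|_\zeta\le L\Lambda|F(\zeta)|$. We have
\[
G(w)Y_\zeta(w)=\Delta_\zeta(w)-\frac{G(w)-G(\zeta)}{w-\zeta}\,h(\zeta).
\]
The last term is a polynomial in $\zeta$ supported in $[L,x_1+R)$, where the coefficients of $\Phi$ equal $1$. Integration against $\Phi(z/\zeta)$ therefore just replaces $\zeta$ by $z$ in that term. After cancellation we obtain
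\[
G(w)H(z,w)=F(z)+(w-z)\int_{|\zeta|=\rho}\Phi(z/\zeta)\,\Delta_\zeta(w).
\]
Multiplication by $w-\omega$ has norm at most $2/L$ with respect to $|\cdot|_{\rho\omega}$. Hence \eqref{eq:growth} and \eqref{eq:decay} give
\[
|GH(\omega,\cdot)|_{\rho\omega}\le|F(\omega)|+C\Lambda\int_{\xi\in\T}\Theta(\omega/\xi)\,|F(\rho\xi)| .
\]
The support of $F$ is shorter than $M$, so $M^{-1}\sum_\omega|F(\omega)|^2=\|F\|_2^2$. By the Cauchy--Schwarz inequality and \eqref{eq:kernel},
\[
\frac1M\sum_\omega|GH(\omega,\cdot)|_{\rho\omega}^2\le C\Lambda^2\|h\|^2 .
\]
The claim follows from \eqref{eq:sampling} and item 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:one}]
We may assume $n\ge8L_0$. If $v\in\sum_\omega V_{J,\omega}\otimes E$ and $J=[x_0,x_1)$, then $Gv$ is supported in $(x_0-3L/4,x_1+7L/8)$. For the intervals in the first line of \eqref{eq:intervals}, these sets lie in $(L/4,17L)$ and in $(n-17L,n-L/8)$, respectively. The scales are geometric, so the sets have bounded overlap. The central interval and the end spaces add three more sets. Condition (b) now follows from Lemma \ref{lem:freq}(1).

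For condition (a), apply Lemma \ref{lem:dyadic} to $h\in\Pi_n\otimes E$ and keep the pieces $h^{(0)},\dots,h^{(\ell)}$. They are supported in $[0,n/2)$. The remainder $h'$ is supported in $[L_\ell,n)$. Since the supports of the $Gh^{(i)}$ have bounded overlap, $\|h'\|^2\le C\Lambda^6\|h\|^2$.

Apply the same step to $z^{n-1}h'(1/z)$ with the symbol $W(1/z)$, and reflect back. The new pieces are supported in $[n/2,n)$, so the new remainder is supported in $[L_\ell,n-L_\ell)$. We have now split $h$ into one piece in each end space and one piece supported in each interval of \eqref{eq:intervals}. Their squared norms add up to at most $C\Lambda^{12}\|h\|^2$. Lemma \ref{lem:freq}(2) completes the proof.
\end{proof}

\section{Extension to the multi-dimensional case}\label{sec:multi}

From now on the constants may depend on $m,d,r,k$, and on nothing else. Write $z=(z_1,z')$ and $\n'=(n_2,\dots,n_m)$. We apply Section \ref{sec:one} with
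\begin{equation}\label{eq:W}
E=\Pi_{n_2}\otimes\dots\otimes\Pi_{n_m}\otimes\C^d,\qquad W(z_1)=T_{\n'}\big(\f(z_1,\cdot)\big),
\end{equation}
so that $\|h\|=\|h\|_\f$. Let $\cC_r^+$ be the set of symbols in $\cC_r$ that are positive definite on $\T^m$.

\begin{definition}
Let $\lambda(\n')\in[1,\infty]$ be the least constant with the following property. For every $\f\in\cC_r^+$ and every $E$-valued polynomial $h(z_1)$, of any degree, there is an $E$-valued polynomial $q(z_1)$ with
\[
\deg q\le k,\qquad q(0)=h(0),\qquad \|q\|_\f\le\lambda(\n')\,\|h\|_\f .
\]
\end{definition}

In terms of the grid, the first layer of a vector must be completed within $k$ further layers, at comparable energy and without leaving the box in the other directions. The class $\cC_r^+$ is invariant under permutations of the variables. Hence $\lambda$ is symmetric in its arguments, and the same function serves for every direction.

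\begin{theorem}\label{th:ext}
There is $k_0=k_0(m,d,r)$, equal to $0$ if $d=1$, such that $\sup_{\n'}\lambda(\n')<\infty$ for every $k\ge k_0$.
\end{theorem}

We first record two invariance properties of the class. Then we prove an exponential bound for $\lambda$, and finally we improve it to a uniform one.

\subsection{Changes of variable}

\begin{lemma}\label{lem:mobius}
Let $\f\in\cC_r^+$.
\begin{enumerate}
\item If $\lambda(\n')<\infty$, the symbols $W(z_1)$ and $W(1/z_1)$ of \eqref{eq:W} have the extension property with constant $C\lambda(\n')$.
\item For every $V\in\cV_{n_1}$ there are $b\le8L_0$, a linear bijection $U:V\to\Pi_b$ and a symbol $\f^V\in\cC_r^+$ such that $\|Uv\|_{\f^V}\asymp\|v\|_\f$ for all $v\in V\otimes\C[z']^d$. Here $U$ acts on the variable $z_1$ only.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|a|<1$ put $\mu_a(w)=(a+w)/(1+\bar aw)$ and $U_{a,j}\,g=(1+\bar aw)^j\,g\circ\mu_a$. The map $U_{a,j}$ is a bijection of the polynomials of degree at most $j$, and $(U_{a,j}\,g)(0)=g(a)$. It sends $(z-a)^i$ to $(1-|a|^2)^iw^i(1+\bar aw)^{j-i}$. In the bases $(z-a)^i/(1-|a|^2)^i$ and $w^i$, its matrix is thus triangular with unit diagonal and bounded entries. So $\|U_{a,D}\,g\|_2\asymp|g|_a$ for $\deg g\le D$.

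Define $\f^a(w,z')=|1+\bar aw|^{2R}\,\f(\mu_a(w),z')$. This symbol belongs to $\cC_r^+$: in \eqref{eq:class}, replace $\sigma_\nu$ by $|1+\bar aw|^{2r}\sigma_\nu(\mu_a(w),z')$ and $\p_\nu$ by $U_{a,r}\,\p_\nu$. For $E$-valued $q$ with $\deg q\le k$,
\begin{equation}\label{eq:mobius}
\|U_{a,k}\,q\|_{\f^a}=\|U_{a,D}(Gq)\|_2\asymp|Gq|_a .
\end{equation}

1. Given $y\in E$, the function $h(w)=G(\mu_a(w))^{-1}G(a)y$ is analytic near the closed disc. It satisfies $h(0)=y$ and $\|h\|_{\f^a}\le2^R|G(a)y|$. Apply the definition of $\lambda$ to its Taylor polynomials and pass to the limit. This gives $\tilde q$ of degree at most $k$ with $\tilde q(0)=y$ and $\|\tilde q\|_{\f^a}\le2^R\lambda(\n')|G(a)y|$. By \eqref{eq:mobius}, $q=U_{a,k}^{-1}\,\tilde q$ has the properties required in Definition \ref{def:ext}. The same argument applies to $\f(1/z_1,z')$, which is in $\cC_r^+$ with rows $z_1^r\p_\nu(1/z_1,z')$.

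2. For an end space, or for $V=\Pi_{n_1}$ with $n_1<8L_0$, take a shift for $U$ and $\f^V=\f$. For $V=V_{J,\omega}$ take $U\big(\Psi(\cdot/\omega)q\big)=L^{1/2}U_{\rho\omega,k}\,q$ and $\f^V=\f^{\rho\omega}$. The equivalence follows from \eqref{eq:mobius} and Lemma \ref{lem:freq}(1), whose constants do not depend on $\n'$.
\end{proof}

The second change of variable is a dilation, and it is the reason for the form \eqref{eq:class}. Let $\sigma\ge0$ be a nonzero scalar trigonometric polynomial in one variable, of degree at most $r$ and with mean $\bar\sigma$. Write $\sigma=|s|^2$, where $s$ has no zeros in the open disc. Factoring $s$ shows that $|s|\le2^r|s(0)|$ on $\T$ and $|s(z)|\ge2^{-r}|s(0)|$ for $|z|\le1/2$. Also $|s(0)|^2\le\bar\sigma$. Hence, if $0\le\tau\le1/2$ and the polynomial $g$ is divisible by $z^t$, then
\begin{equation}\label{eq:scalar}
\sigma\le4^r\bar\sigma,\qquad
\bar\sigma\int_\T|g(\tau z)|^2\le16^r\int_\T|(sg)(\tau z)|^2\le16^r\tau^{2t}\int_\T\sigma|g|^2 .
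\end{equation}

For $\f$ as in \eqref{eq:class}, let $\bar\sigma_\nu(z')$ be the mean of $\sigma_\nu$ over $z_1$, and put
\[
\f_\tau(z)=\sum_\nu\bar\sigma_\nu(z')\,\p_\nu(\tau z_1,z')^H\p_\nu(\tau z_1,z'),\qquad h_\tau(z)=h(\tau z_1,z').
\]

\begin{lemma}\label{lem:dilation}
Let $0<\tau\le1/2$. Then $\f_\tau\in\cC_r$, and with $C$ independent of $\tau$ and of $t\ge0$,
\begin{align*}
\|h_\tau\|_{\f_\tau}&\le C\tau^t\|h\|_\f&&\text{if $z_1^t$ divides $h$},\\
\|q\|_\f&\le C\tau^{-k-r}\|q_\tau\|_{\f_\tau}&&\text{if $\deg_{z_1}q\le k$}.
\end{align*}
\end{lemma}

\begin{proof}
Each $\bar\sigma_\nu$ is a nonnegative trigonometric polynomial of degree at most $r$, so $\f_\tau\in\cC_r$. For the first inequality, apply \eqref{eq:scalar} to $\sigma_\nu$ and $g=\p_\nu h$ for fixed $z'$, then integrate and sum. For the second, use $\sigma_\nu\le4^r\bar\sigma_\nu$ and $\deg_{z_1}\p_\nu q\le k+r$.
\end{proof}

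\subsection{An exponential bound}

The next proof combines Dickson's lemma, which says that every subset of $\mathbb N_0^{2m}$ has finitely many minimal elements \cite{CLO}, with the weighted $\ell^1$ norms familiar from the Grauert--Hironaka division theorem. Inequalities between multi-indices are componentwise.

\begin{lemma}\label{lem:exp}
There are $k_0$ and $C$, depending only on $m,d,r$, such that $\lambda(\n')\le C^{1+n_2+\dots+n_m}$ for all $k\ge k_0$ and all $\n'$.
\end{lemma}

\begin{proof}
Given $\f\in\cC_r^+$, let $P$ be the matrix polynomial with rows $(\int_{\T^m}\sigma_\nu)^{1/2}\p_\nu$. Using \eqref{eq:scalar} in each variable in turn, we get
\[
\|(Ph)(z/2)\|_2\le C\|h\|_\f,\qquad \|h\|_\f\le C\|Ph\|_2
\]
for all polynomials $h$. In particular $h\mapsto Ph$ is injective. The columns of the coefficients of $P$ span a space of dimension at most $e=d(r+1)^m$. After an isometry we may therefore assume that $P$ has $e$ rows. It suffices to prove the following claim.

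\smallskip
\emph{There are $k_0$ and $C$ with this property. Let $P$ be an $e\times d$ matrix polynomial of degree at most $r$ in each variable that is injective on polynomials, and let $h$ have multidegree at most $\kappa\in\mathbb N_0^m$. Then there is $q$ of multidegree at most $\kappa$ with $\deg_{z_1}q\le k_0$, $q(0,z')=h(0,z')$ and}
\[
\|Pq\|_2\le C^{1+\kappa_2+\dots+\kappa_m}\,\|(Ph)(z/2)\|_2 .
\]

Suppose not. For each $i\ge1$ choose $P_i$ for which the property fails with $k_0=C=i$. The space
\[
X_\kappa^i=\{P_ih:\ h\text{ has multidegree at most }\kappa\}
\]
consists of $\C^e$-valued polynomials of multidegree at most $\kappa+\mathbf r$, where $\mathbf r=(r,\dots,r)$. By injectivity, its dimension does not depend on $i$. Passing to a diagonal subsequence, we may assume that for every $\kappa$ the spaces $X^i_\kappa$ converge in the Grassmannian to a space $X_\kappa$ of the same dimension.

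Order the monomials $z^\beta\mathbf e_l$, $1\le l\le e$, lexicographically by $(\beta_1,\dots,\beta_m,l)$. The \emph{initial monomial} of a nonzero polynomial is the least one that occurs in it. Let $I_\kappa$ be the set of initial monomials of the elements of $X_\kappa$. By Gaussian elimination, $|I_\kappa|=\dim X_\kappa$. For each $l$, apply Dickson's lemma to
\[
\{(\beta,\kappa+\mathbf r-\beta):\ \kappa\in\mathbb N_0^m,\ z^\beta\mathbf e_l\in I_\kappa\}\subseteq\mathbb N_0^{2m}.
\]
We obtain finitely many polynomials $g_j\in X_{\kappa^j}$, whose initial monomials $\mu_j$ have coefficient $1$, such that
\begin{equation}\label{eq:dickson}
\text{every }\mu\in I_\kappa\text{ equals }z^\alpha\mu_j\text{ for some $j$ and some $\alpha\ge0$ with }\alpha+\kappa^j\le\kappa .
\end{equation}

Let the integer $Q$ exceed $e$ and all exponents occurring in the $g_j$. For $0<\delta\le1/4$ define
\[
\Big\|\sum c_{\beta l}z^\beta\mathbf e_l\Big\|_*=\sum|c_{\beta l}|\,\delta^{\beta_1Q^m+\dots+\beta_mQ+l}.
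\]
On the monomials occurring in the $g_j$, the exponent of $\delta$ is strictly increasing in the lexicographic order. We can thus fix $\delta$ so small that $\|g_j-\mu_j\|_*<\frac12\|\mu_j\|_*$ for all $j$. For all large $i$ there are then polynomials $h_j$, depending on $i$ and of multidegree at most $\kappa^j$, with $\|P_ih_j-\mu_j\|_*\le\frac12\|\mu_j\|_*$.

Fix such an $i$ and an arbitrary $\kappa$. For each $\mu\in I_\kappa$ choose $\alpha$ and $j$ as in \eqref{eq:dickson}, and put $b_\mu=z^\alpha h_j$. Then $b_\mu$ has multidegree at most $\kappa$. Multiplication by $z^\alpha$ scales $\|\cdot\|_*$ by a constant, so $\|P_ib_\mu-\mu\|_*\le\frac12\|\mu\|_*$. Consequently
\begin{equation}\label{eq:basis}
\frac12\sum_\mu|c_\mu|\,\|\mu\|_*\le\Big\|P_i\sum_\mu c_\mu b_\mu\Big\|_*\le\frac32\sum_\mu|c_\mu|\,\|\mu\|_*
\end{equation}
for all scalars $c_\mu$. The $b_\mu$ are therefore independent. Their number is $\dim X^i_\kappa$, so they form a basis of the $\C^d$-valued polynomials of multidegree at most $\kappa$.

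Expand $h=\sum c_\mu b_\mu$, and let $q$ be the sum of the terms with $\alpha_1=0$. Then $q(0,z')=h(0,z')$ and $\deg_{z_1}q\le\max_j\kappa^j_1$. By \eqref{eq:basis}, the bound $\delta\le1/4$ and the Cauchy--Schwarz inequality,
\[
\|P_iq\|_*\le3\|P_ih\|_*\le C'\|(P_ih)(z/2)\|_2 .
\]
The degree bounds on $q$ give $\|P_iq\|_2\le(C'')^{1+\kappa_2+\dots+\kappa_m}\|P_iq\|_*$. The numbers $\max_j\kappa_1^j$, $C'$ and $C''$ do not depend on $i$, $\kappa$ or $h$. For large $i$ this contradicts the choice of $P_i$.
\end{proof}

\subsection{Uniform bounds and proof of optimality}

\begin{proof}[Proof of Theorem \ref{th:ext}]
If $d=1$, take $q=h(0,z')$. Inequality \eqref{eq:scalar}, with $\sigma=\f(\cdot,z')$, with $R$ in place of $r$, and with $t=0$ and $\tau\to0$, gives $\lambda(\n')\le4^R$ for every $k\ge0$.

In general, let $k_0$ be as in Lemma \ref{lem:exp} and let $k\ge k_0$. We prove by induction on $j=0,\dots,m-1$ that there is a constant $C_j\ge1$ such that, for all integers $K\ge1$,
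\begin{equation}\label{eq:induction}
\lambda(\n')\le C_j^{\,K}\qquad\text{whenever at most $j$ entries of $\n'$ exceed $K$.}
\end{equation}
The case $j=0$ is Lemma \ref{lem:exp}. The case $j=m-1$ with $K=1$ is the theorem.

Assume \eqref{eq:induction} for some $j\le m-2$, and let exactly $j+1$ entries of $\n'$ exceed $K$. By symmetry we may suppose $n_2>K$. Put $\lambda=\lambda(\n')$, which is finite by Lemma \ref{lem:exp}. Take $\f\in\cC_r^+$ and an $E$-valued polynomial $h$ with $\|h\|_\f=1$. The integer $t\ge L_0$ and the number $0<\tau\le1/2$ will be chosen at the end.

\emph{Step 1: shorten the first direction.}
By Lemmas \ref{lem:mobius}(1) and \ref{lem:trunc}, the $E$-valued polynomial $h'=S_th$ has degree less than $4t$, is congruent to $h$ modulo $z_1^t$, and satisfies $\|h'\|_\f\le C\lambda$. Put $u=h'_\tau$. Lemma \ref{lem:dilation}, applied separately to $h$ and to $h'-h$, gives $\|u\|_{\f_\tau}\le C(1+\tau^t\lambda)$. For small $\varepsilon>0$, the symbol $\g=\f_\tau+\varepsilon I_d\in\cC_r^+$ therefore satisfies
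\begin{equation}\label{eq:u}
\|u\|_\g\le C(1+\tau^t\lambda).
\end{equation}

\emph{Step 2: split in the second direction.}
The sizes of $u$ in the directions other than the second are $(4t,n_3,\dots,n_m)$. At most $j$ of them exceed $K+4t$. We apply \eqref{eq:induction}, Lemma \ref{lem:mobius}(1) and Theorem \ref{th:one} in the variable $z_2$. This gives $u=\sum_{V\in\cV_{n_2}}u_V$, where $u_V$ lies in $V$ as a function of $z_2$, has the same sizes as $u$ in the other directions, and
\[
\sum_V\|u_V\|_\g^2\le C\,C_j^{14(K+4t)}\|u\|_\g^2 .
\]

\emph{Step 3: treat each piece.}
Let $U$ and $\g^V$ be given by Lemma \ref{lem:mobius}(2) in the variable $z_2$. The sizes of $Uu_V$ in the directions $2,\dots,m$ are $(b,n_3,\dots,n_m)$. At most $j$ of them exceed $K+8L_0$. We apply \eqref{eq:induction} to $Uu_V$ and $\g^V$, and map the result back by $U^{-1}$. Since $U$ acts only on $z_2$, we obtain $v_V\in\Pi_{k+1}\otimes E$, lying in $V$ as a function of $z_2$, with
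\[
v_V(0,z')=u_V(0,z'),\qquad \|v_V\|_\g\le C\,C_j^{K+8L_0}\|u_V\|_\g .
\]
Let $v=\sum_Vv_V$. By Step 2 and condition (b) in Theorem \ref{th:one},
\begin{equation}\label{eq:v}
\|v\|_\g\le C_*^{K+t}\|u\|_\g .
\end{equation}
The constant $C_*\ge1$ depends only on $m,d,r,k$ and $C_j$. In particular it does not depend on $\tau$, because all the estimates used are uniform over $\cC_r^+$.

\emph{Step 4: absorb.}
Define $q\in\Pi_{k+1}\otimes E$ by $q_\tau=v$. Then $q(0,z')=u(0,z')=h(0,z')$. Lemma \ref{lem:dilation} and $\f_\tau\le\g$ give $\|q\|_\f\le C\tau^{-k-r}\|v\|_\g$. We insert \eqref{eq:u} and \eqref{eq:v} and take the supremum over $\f$ and $h$:
\[
\lambda\le C\tau^{-k-r}\,C_*^{K+t}\,(1+\tau^t\lambda).
\]
With $\tau=1/(2C_*)$ this becomes
\[
\lambda\le C'C_*^{K+t}+C'C_*^K2^{-t}\lambda .
\]
Choose $t=t_0K$, where the integer $t_0\ge L_0$ is so large that $C'C_*^K2^{-t_0K}\le1/2$ for all $K\ge1$. Since $\lambda$ is finite, $\lambda\le2C'C_*^{(1+t_0)K}$. This proves \eqref{eq:induction} for $j+1$.
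\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Theorem \ref{th:ext}, Lemma \ref{lem:mobius}(1) and Theorem \ref{th:one}, the splitting by $\cV_{n_i}$ in any single direction $i$ is stable, with constants uniform in $\n$ and in $\f\in\cC_r^+$.

We show by downward induction on $i$ that the same is true of the simultaneous splitting in the directions $i,\dots,m$. The case $i=m$ was just noted. For $i<m$, split first in direction $i$. By Lemma \ref{lem:mobius}(2), each resulting subspace is uniformly isomorphic to a full space of polynomials, with size $b$ in direction $i$ and with the energy norm of some $\f^V\in\cC_r^+$. The isomorphism acts only on $z_i$, so it respects the splitting in the directions $i+1,\dots,m$. That splitting is uniformly stable by the induction hypothesis, and the constants multiply.

For $i=1$ we obtain the stability of \eqref{eq:spaces}, and Theorem \ref{th:schwarz} gives \eqref{eq:main} for $\f\in\cC_r^+$. For $\f\in\cC_r$ with $T_\n(\f)$ nonsingular, apply this to $\f+\varepsilon I_d$ and let $\varepsilon\to0$. The subspaces do not depend on $\varepsilon$, so all the matrices in \eqref{eq:main} converge. The cost was established in Section \ref{sec:method}.
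\end{proof}

\section{Finite element matrices and curves of zeros}\label{sec:appl}

\subsection{Stiffness and least squares matrices}

Let $\phi_1,\dots,\phi_d$ be compactly supported, possibly vector-valued, functions on $\mathbb R^m$. Let $\mathcal L$ be a matrix differential operator with constant coefficients such that $\mathcal L\phi_l\in L^2$. Consider the Galerkin matrix of the energy $\int_{\mathbb R^m}|\mathcal Lu|^2$ on the translates $\phi_l(\cdot-x)$, $0\le x<\n$. It is a matrix $T_\n(\f)$, assembled from a single positive semidefinite element matrix. Factoring the element matrix gives $\f=\sum_\nu\p_\nu^H\p_\nu$, with degrees bounded in terms of the supports of the $\phi_l$. Hence $\f\in\cC_r$ with $r$ independent of $\mathcal L$.

For fixed generators, Theorem \ref{th:main} thus gives one family of subspaces and one constant for all operators $\mathcal L$. This applies to the symbols of the Lagrangian elements considered in \cite{BDFF}, of splines and of edge elements. The bound is uniform in the strength and direction of the anisotropy for diffusion, in the Lam\'e parameters for nearly incompressible elasticity, and in the positive mass coefficient for curl--curl and grad--div problems.

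The theorem also applies to $T_\n(P^HP)$ for any stencil $P$. This is the matrix of the normal equations for convolution by $P$ on vectors supported in the box, and $P$ may be a Helmholtz or wave stencil. Finally, by Section \ref{sec:sub}, it extends to every matrix spectrally equivalent to one of the above. This includes variable coefficients comparable to constant ones and the symbols of Lemma \ref{lem:class}(3).

\subsection{Symbols beyond multigrid with bounded stencils}

Let $m=2$ and write symbols as functions of the angles $\theta$. Consider a Galerkin hierarchy with coarsening by two in both directions and polynomial projector symbols $\p_j$ of size $d_j\times d_{j+1}$. Let $\mathbf P_j(\theta)$ be the block column with entries $\p_j(\theta+\pi\eta)$, $\eta\in\{0,1\}^2$. Let $\mathbf F_j(\theta)$ be the block diagonal matrix with entries $\f_j(\theta+\pi\eta)$. The coarse symbols are
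\[
\f_{j+1}(2\theta)=\tfrac14\,\mathbf P_j(\theta)^H\mathbf F_j(\theta)\mathbf P_j(\theta).
\]
In terms of symbols, the positivity condition and the approximation property used in \cite{BDFF} read
\begin{equation}\label{eq:approx}
\mathbf P_j^H\mathbf P_j>0,\qquad I-\mathbf P_j(\mathbf P_j^H\mathbf P_j)^{-1}\mathbf P_j^H\le\gamma^{(j)}\,\mathbf F_j\quad\text{for some }\gamma^{(j)}<\infty .
\end{equation}

\begin{proposition}\label{prop:curve}
Suppose that $\det\f_0$ vanishes on a smooth arc of nonzero curvature, and that \eqref{eq:approx} holds and $\det\f_j\not\equiv0$ for all $j$. Then the degree of $\det\f_j$ tends to infinity. In particular, the stencils and the block sizes cannot both remain bounded.
\end{proposition}

\begin{proof}
Let $\f_j(\theta)y=0$ with $y\ne0$. The vector $(y,0,0,0)$ lies in the kernel of $\mathbf F_j(\theta)$. By \eqref{eq:approx} it equals $\mathbf P_j(\theta)y'$ for some $y'\neq0$, and then $\f_{j+1}(2\theta)y'=0$. By induction, $\det\f_j(2^j\theta)=0$ for all $\theta$ on the arc.

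Let $\mu$ be a probability measure with a smooth, compactly supported density on the arc. Its Fourier coefficients tend to zero by van der Corput's lemma \cite[Chapter VIII]{Stein}. Put $g_j=\det\f_j/\|\det\f_j\|_2$. Along any subsequence on which the degree of $g_j$ is bounded, expanding $|g_j|^2$ in its Fourier series gives $\int|g_j(2^j\theta)|^2\,d\mu(\theta)\to1$. But this integral is zero.
\end{proof}

The symbol $(1-\cos\theta_1-\cos\theta_2)^2$, the square of a discrete Helmholtz symbol, vanishes on such an arc. Theorem \ref{th:main} covers it with $k=0$.

\section{Conclusions and future developments}\label{sec:concl}

We have shown that one explicit family of subspaces gives a spectrally equivalent preconditioner for every nonsingular multilevel block-Toeplitz matrix with a symbol in $\cC_r$. The location, number, order and geometry of the zeros play no role, and one iteration costs the same order as a circulant preconditioner.

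Three questions remain open. First, in three or more variables we do not treat matrix-valued symbols that are not comparable to an admissible one, because the dilation in Lemma \ref{lem:dilation} needs the representation \eqref{eq:class}. Second, for $d>1$ the integer $k_0$ and the constant in \eqref{eq:main} come from a compactness argument and are not estimated. The windows were chosen for the convenience of the proof, and we make no claim about practical speed or rounding errors. Third, an iteration costs $O(N\log N)$, whereas a V-cycle costs $O(N)$ in the cases where it applies. We do not know whether the logarithm can be removed for the whole class.

\begin{thebibliography}{99}
\small

\bibitem{AD} A.~Aric\`o and M.~Donatelli, \emph{A V-cycle multigrid for multilevel matrix algebras: proof of optimality}, Numer. Math., 105 (2007), pp.~511--547.

\bibitem{ADS} A.~Aric\`o, M.~Donatelli, and S.~Serra-Capizzano, \emph{V-cycle optimal convergence for certain (multilevel) structured linear systems}, SIAM J. Matrix Anal. Appl., 26 (2004), pp.~186--214.

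\bibitem{BDFF} M.~Bolten, M.~Donatelli, P.~Ferrari, and I.~Furci, \emph{A symbol based analysis for multigrid methods for block-circulant and block-Toeplitz systems}, arXiv:2101.06434.

\bibitem{BDFF2} M.~Bolten, M.~Donatelli, P.~Ferrari, and I.~Furci, \emph{Analysis on aggregation and block smoothers in multigrid methods for block Toeplitz linear systems}, arXiv:2403.02139.

\bibitem{BL} A.~Brandt and I.~Livshits, \emph{Wave-ray multigrid method for standing wave equations}, Electron. Trans. Numer. Anal., 6 (1997), pp.~162--181.

\bibitem{BHYY} F.~Bu, T.~Hyt\"onen, D.~Yang, and W.~Yuan, \emph{Besov--Triebel--Lizorkin-type spaces with matrix $A_\infty$ weights}, arXiv:2501.03050.

\bibitem{CLO} D.~Cox, J.~Little, and D.~O'Shea, \emph{Ideals, Varieties, and Algorithms}, 4th ed., Springer, 2015.

\bibitem{Dri} M.~A. Dritschel, \emph{Factoring non-negative operator valued trigonometric polynomials in two variables}, arXiv:1811.06005.

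\bibitem{DKMV} M.~A. Dritschel, I.~Klep, S.~McCullough, and J.~Vol\v{c}i\v{c}, \emph{Addendum to ``Factoring non-negative operator valued trigonometric polynomials in two variables''}, arXiv:2608.23073.

\bibitem{DR} M.~A. Dritschel and J.~Rovnyak, \emph{The operator Fej\'er--Riesz theorem}, arXiv:0903.3639.

\bibitem{FS} G.~Fiorentino and S.~Serra, \emph{Multigrid methods for symmetric positive definite block Toeplitz matrices with nonnegative generating functions}, SIAM J. Sci. Comput., 17 (1996), pp.~1068--1081.

\bibitem{FH} R.~Fischer and T.~Huckle, \emph{Multigrid methods for anisotropic BTTB systems}, Linear Algebra Appl., 417 (2006), pp.~314--334.

\bibitem{FJ} M.~Frazier and B.~Jawerth, \emph{A discrete transform and decompositions of distribution spaces}, J. Funct. Anal., 93 (1990), pp.~34--170.

\bibitem{FR} M.~Frazier and S.~Roudenko, \emph{Littlewood--Paley theory for matrix-weighted function spaces}, arXiv:1906.00149.

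\bibitem{George} A.~George, \emph{Nested dissection of a regular finite element mesh}, SIAM J. Numer. Anal., 10 (1973), pp.~345--363.

\bibitem{Hack} W.~Hackbusch, \emph{The frequency decomposition multi-grid method. Part I: Application to anisotropic equations}, Numer. Math., 56 (1989), pp.~229--245.

\bibitem{Hon} S.~Y. Hon, C.~Li, R.~L. Sormani, R.~Krause, and S.~Serra-Capizzano, \emph{Symbol-based multilevel block $\tau$ preconditioners for multilevel block Toeplitz systems: GLT-based analysis and applications}, arXiv:2409.20363.

\bibitem{HS} T.~Huckle and J.~Staudacher, \emph{Multigrid preconditioning and Toeplitz matrices}, Electron. Trans. Numer. Anal., 13 (2002), pp.~81--105.

\bibitem{NSV} D.~Noutsos, S.~Serra-Capizzano, and P.~Vassalos, \emph{Matrix algebra preconditioners for multilevel Toeplitz systems do not insure optimal convergence rate}, Theoret. Comput. Sci., 315 (2004), pp.~557--579.

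\bibitem{Oswald} P.~Oswald, \emph{Multilevel Finite Element Approximation}, Teubner, 1994.

\bibitem{ST} S.~Serra-Capizzano and E.~Tyrtyshnikov, \emph{Any circulant-like preconditioner for multilevel matrices is not superlinear}, SIAM J. Matrix Anal. Appl., 21 (1999), pp.~431--439.

\bibitem{SpT} D.~A. Spielman and S.-H. Teng, \emph{Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems}, SIAM J. Matrix Anal. Appl., 35 (2014), pp.~835--885.

\bibitem{Stein} E.~M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{StT} J.-O. Str\"omberg and A.~Torchinsky, \emph{Weighted Hardy Spaces}, Lecture Notes in Math. 1381, Springer, 1989.

\bibitem{Volberg} A.~Volberg, \emph{Matrix $A_p$ weights via $S$-functions}, J. Amer. Math. Soc., 10 (1997), pp.~445--466.

\bibitem{Widman} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math., 5 (1971), pp.~299--308.

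\bibitem{Xu} J.~Xu, \emph{Iterative methods by space decomposition and subspace correction}, SIAM Rev., 34 (1992), pp.~581--613.

\end{thebibliography}
\end{document}
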